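\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\OO}{\mathscr O}
\newcommand{\DD}{\mathscr D}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\pat}{\partial}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ima}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\title[Uniform estimates for oscillatory integrals]{Uniform Estimates for
Oscillatory Integrals on the Unfolding of a Singularity}
\author{Claude}
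\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $-\alpha$ be the largest root of the reduced Bernstein--Sato polynomial of
a singularity $(\OO_n,f)$, and $m$ its multiplicity. We prove that integrals
over Lefschetz thimbles are $O(\lambda^{-\alpha}(\log\lambda)^{m-1})$
uniformly on the universal unfolding of an isolated singularity. This is
optimal. The same uniform estimate holds for real oscillatory integrals, for
every analytic deformation of a real analytic phase in any dimension. Thus
Arnold's conjecture on uniform estimates, which is false for the real
oscillation index, is true for the complex one.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a nonzero holomorphic germ at $0\in\CC^n$ with $f(0)=0$ and
$df(0)=0$, and let $b_f(s)$ be its Bernstein--Sato polynomial. Write $-\alpha$
for the largest root of $\tilde b_f(s)=b_f(s)/(s+1)$ and $m$ for its
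multiplicity. The rational number $\alpha\in(0,n/2]$ is the minimal exponent
of $f$ (ref.\ \cite{Sa3}). For an isolated critical point, $-\alpha$ is the
complex oscillation index of \cite{AGV}. A deformation $f_t$ of $f=f_0$ gives
rise to two kinds of integrals.

The first kind belongs to the Landau--Ginzburg model of an isolated
singularity. Wen and Fan \cite{WF} solved the Neumann problem for
$\bar\pat+\pat f\wedge$ and computed the cohomology of the Koszul complex of
$f$ on Bergman spaces. Their purpose was to do analysis on the whole universal
unfolding, which the Schr\"odinger operators of \cite{Fa} in general do not
reach. The Koszul complex is the limit, as $\lambda\to\infty$, of the complex
$(\Omega^*,\lambda^{-1}d-df_t\wedge)$. The periods of the latter are integrals
of $e^{-\lambda f_t}$ over Lefschetz thimbles, and both the Frobenius
structure and the $tt^*$ geometry of the unfolding are built from them (ref.\
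\cite{He}). Stationary phase describes them for a fixed generic $t$, but its
coefficients blow up when critical points come together.

The second kind arises when $f_t$ is real. These are the integrals
$\int_{\RR^n}e^{i\lambda f_t}\chi\,dx$ of wave optics and harmonic analysis.
Arnold \cite{Ar} conjectured that their rate of decay at $t=0$ persists
uniformly for small $t$. This was proved for simple and parabolic
singularities by Duistermaat \cite{Du} and Colin de Verdi\`ere \cite{Co}, and
for hyperbolic singularities and for $n=2$ by Karpushkin \cite{Ka1,Ka2}.
Varchenko \cite{Va} disproved it for $n=3$: the real oscillation index is not
even semicontinuous. The exponent $\alpha$ is semicontinuous, by work of
Varchenko, Steenbrink \cite{St} and Musta\c t\u a--Popa \cite{MP2}. However,
this gives an estimate for each $t$ with no control of the constant. Stability
is known for the complex integrals $\int|f|^{-2c}$ (ref.\ \cite{DK,PS}) and in
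part for their real analogues (ref.\ \cite{PSS}), but such integrals do not
see exponents larger than $1$.

In this paper we prove the uniform estimate with the pair $(\alpha,m)$ for
both kinds of integrals. Suppose first that the critical point is isolated.
Let $D$ be a Milnor ball, and let $\eta>0$ be so small that the fibres
$f^{-1}(c)$, $|c|\le2\eta$, are transverse to $\pat D$. Call $(t,u)$ a
\emph{Morse pair} if $f_t$ has exactly one critical point in $\bar D$ over the
segment $[u,u+\eta]$, and this point is nondegenerate with value $u$. For
small $t$, the \emph{thimble} $\Gamma_{t,u}$ is a generator of
\begin{equation}\label{eq:thimble}
H_n\bigl(\bar D\cap f_t^{-1}[u,u+\eta],\
\bar D\cap f_t^{-1}(u+\eta)\bigr)\cong\ZZ .
\end{equation}

\begin{thm}\label{thm:complex}
Let $f$ have an isolated critical point, and let $f_t(z)$ and $\varphi_t(z)$
be holomorphic near $\bar D\times\{0\}\subset\CC^n\times\CC^k$, with $f_0=f$.
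There are $\epsilon,C>0$ such that
\[
\Bigl|\int_{\Gamma_{t,u}}e^{-\lambda(f_t-u)}\varphi_t\,
dz_1\wedge\dots\wedge dz_n\Bigr|
\le C\lambda^{-\alpha}(\log\lambda)^{m-1}
\]
for all $\lambda\ge2$ and all Morse pairs $(t,u)$ with $|t|<\epsilon$.
\end{thm}

For the universal unfolding and $\varphi=1$ this cannot be improved. As
$t\to0$ along a generic curve, the thimbles tend to a basis of cycles for $f$,
and one of the limiting integrals has exactly this order (ref.\ \cite{Ma},
\cite[Vol.\ II]{AGV}). In the second main result the critical point need not
be isolated.

\begin{thm}\label{thm:real}
Let $f_t(x)$ be real valued and real analytic near the origin of
$\RR^n\times\RR^k$. Suppose that $f_0\not\equiv0$, $f_0(0)=0$ and $df_0(0)=0$,
and let $(\alpha,m)$ belong to the complexification $f$ of $f_0$. There are
$\epsilon,C>0$ and a neighborhood $U$ of $0\in\RR^n$ such that
\begin{equation}\label{eq:real}
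\Bigl|\int_{\RR^n}e^{i\lambda f_t(x)}\chi(x)\,dx\Bigr|
\le C\,\|\chi\|_{C^{n+2}}\,\lambda^{-\alpha}(\log\lambda)^{m-1}
\end{equation}
for all $\lambda\ge2$, $|t|<\epsilon$ and $\chi\in C_c^\infty(U)$.
\end{thm}

Both theorems follow from Theorem \ref{thm:general}. By a Fourier transform,
the problem becomes one about integrals of powers of $f_t-c$. The power
$-\alpha$ is the critical one, and the Hodge filtration keeps it under control
along every arc in the space of $(t,c)$. The weight filtration then bounds the
number of logarithms, and a splitting of pure Hodge modules removes one of
them. This is Proposition \ref{pro:nil}, the main point of the proof. Real
analytic geometry turns the estimates along arcs into a uniform estimate.

\begin{cor}\label{cor:smooth}
Let $f$ be real analytic on a closed ball $B\subset\RR^n$ centered at $0$,
with $f(0)=0$, and suppose that $0$ is an isolated critical point of its
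complexification. There are $L,\epsilon,C$ and $U$ such that \eqref{eq:real}
holds with $f+g$ in place of $f_t$, for every real $g\in C^\infty(B)$ with
$\|g\|_{C^L}\le\epsilon$.
\end{cor}

If $f$ is moreover weighted homogeneous of degree one, then $\alpha$ is the
sum of the weights and $m=1$. For example, all small perturbations of a form
of degree $e\ge2$ which is nonsingular over $\CC$ satisfy one bound
$C\lambda^{-n/e}$.

\begin{cor}\label{cor:newton}
In Theorem \ref{thm:real}, suppose that $f$ is nondegenerate over $\CC$ with
respect to its Newton polyhedron. Let the diagonal meet the boundary of the
polyhedron at $(\rho,\dots,\rho)$, in the interior of a face of codimension
$r$, and assume $\rho>1$. Then \eqref{eq:real} holds with
$\lambda^{-1/\rho}(\log\lambda)^{r-1}$ on the right.
\end{cor}

By \cite{Va} this is the exact order of decay at $t=0$. So Arnold's original
conjecture holds for analytic deformations of these phases, in every
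dimension.

\begin{rem}
A particular real integral may decay faster than \eqref{eq:real}, and
Varchenko's example shows that the faster rate need not persist. We do not
determine the best uniform rate in such cases. For nonisolated critical points
we treat only analytic families with finitely many parameters. The Hodge
theory we use is M.~Saito's, rather than the $L^2$ theory of \cite{WF}.
\end{rem}

\begin{rem}
Proposition \ref{pro:lift} adapts the proof of the restriction theorem for
Hodge ideals \cite{MP1}; a version with weights is in \cite{Ol}. That the
first Hodge piece is insensitive to degeneration is familiar from higher Du
Bois singularities \cite{FL}. Counting intervals of monotonicity by
o-minimality, as in Theorem \ref{thm:general}, is an idea of \cite{BGZZ}. For
conjectures on exponential sums which rest on the semicontinuity of $\alpha$,
see \cite{CN}.
\end{rem}

\begin{notn}
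Subanalytic always means globally subanalytic. In Sections 2--4, $m\ge1$ is
any integer and $\alpha=p+\beta$ is any positive rational number with
$p\in\ZZ$ and $0<\beta<1$. Integer exponents are reduced to this case in
Section 5.
\end{notn}

\section{Twisted powers and their Hodge filtration}

We work locally on a complex manifold $X$, with left $\DD$-modules underlying
graded-polarizable mixed Hodge modules. The Hodge filtration $F$ and the
weight filtration $W$ are increasing. We also allow the eigenspace of a fixed
character of a finite cyclic group acting on such a module. All maps below are
equivariant, so the following facts pass to eigenspaces.

\begin{thm}[\cite{Sa1}, \cite{Sa2}]\label{thm:saito}
Let $A$ be a mixed Hodge module on $X$, let $\sigma$ be one of the
coordinates, and let $H=\{\sigma=0\}$.
\begin{enumerate}
\item Mixed Hodge modules form an abelian category, on which $F_k$, $W_l$ and
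$\gr^W_l$ are exact. In particular $F_k(A'+A'')=F_kA'+F_kA''$ for subobjects
of $A$. A subobject of a pure object has a complement.
\item $A$ has a discrete decreasing filtration $V^aA$, $a\in\mathbb Q$, stable
under $\OO_X$, $\sigma\pat_\sigma$ and the derivatives in the other
coordinates, such that $\sigma\pat_\sigma-a$ is nilpotent on $\gr_V^aA$. The
sheaves $F_kV^aA$ are coherent and induce a good filtration on the
$\DD_H$-module $\gr_V^aA$. For $a>-1$ we have
$\sigma F_kV^aA=F_kV^{a+1}A$.
\item The module $\psi A=\gr_V^0A$, with the induced $F$, is a mixed Hodge
module on $H$, and the functor $\psi$ is exact. The operator
$N=\sigma\pat_\sigma$ is a morphism $\psi A\to\psi A(-1)$, so
$F_{k+1}(NA')=N(F_kA')$ for each subobject $A'\subset\psi A$. If $A$ is pure
of weight $w$ outside $H$, then $W$ on $\psi A$ is the monodromy filtration of
$N$ centered at $w-1$.
\item The map $V^0A\to A/\sigma A$ induces a surjection of mixed Hodge modules
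$\pi:\psi A\to A/\sigma A$, and $\pi N=0$. If $H$ is noncharacteristic for
$A$, then $A\to A/\sigma A$ maps $F_k$ into $F_k$ and $W_l$ into $W_{l-1}$.
\end{enumerate}
\end{thm}

Let $d=\dim X$, and let $h$ be a holomorphic function on $X$ whose germs are
all nonzero. Put
\[
\M_h=\OO_X[h^{-1}]\,h^{-\beta}.
\]
This is the direct image of a rank one variation of Hodge structure on
$\{h\ne0\}$, which is an eigenspace for a cyclic covering. We normalize it by
$F_{-1}=0$ and $F_0=W_d=\M_h$ on $\{h\neq0\}$, where it is pure of weight $d$.
Since $\beta\notin\ZZ$, it is also pure of weight $d$ wherever $dh\ne0$.

Let $\B_h=\OO_X[\pat_\tau]\delta$ be the module of the graph $\tau=h$. Put
$s=-\pat_\tau\tau$, and let $U^\gamma\B_h$ be the Kashiwara--Malgrange
filtration along $\tau=0$, indexed so that $s+\gamma$ is nilpotent on
$\gr_U^\gamma$. Define
\[
\ev\Bigl(\sum_jv_j\pat_\tau^j\delta\Bigr)
=\sum_j\beta(\beta+1)\cdots(\beta+j-1)\,v_j\,h^{-\beta-j}\in\M_h .
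\]

\begin{thm}[\cite{Sa2}, \cite{MP2}]\label{thm:powers}\
\begin{enumerate}
\item $F_k\M_h$ consists of the sections $\ev(v)$ with $v\in U^\beta\B_h$ of
degree at most $k$ in $\pat_\tau$. In particular
$F_p\M_h\subset\OO_X\,h^{-\alpha}$.
\item If $v\in U^\beta\B_h$ and $(s+\beta)^lv\in U^{>\beta}\B_h$, then
$\ev(v)\in W_{d+l}\M_h$.
\item If the germs of $h|_H$ are nonzero, then
$\M_h/\sigma\M_h=\M_{h|_H}$ as mixed Hodge modules.
\end{enumerate}
\end{thm}

These are forms of the description of direct images under open embeddings in
\cite[2.8--2.11]{Sa2}, which is analytic. Indeed, shifting $s$ by $\beta$
identifies $U^\beta\B_h$ with the part $U^0$ of the graph module of $\M_h$,
and $\ev$ becomes the coefficient of $\delta$. See also
\cite[Theorem A$'$]{MP2} for (1) and \cite{DLY} for (2). Statement (3) holds
because a mixed Hodge module on which $h$ acts bijectively is determined by
its restriction to $\{h\ne0\}$.

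\begin{defn}
We say that $h$ is \emph{of type $(\alpha,m)$} at $x\in X$ if its germ at $x$
is nonzero and $h^{-\alpha}\in F_pW_{d+m}\M_h$ near $x$.
\end{defn}

This is an open condition on $x$, and it holds if $h(x)\ne0$.

\begin{lem}\label{lem:b}
Let $h(x)=0$. Suppose that the polynomial $\tilde b_h$ at $x$ has no root
larger than $-\alpha$, and vanishes to order at most $m$ at $-\alpha$. Then
$h$ is of type $(\alpha,m)$ at $x$. This applies in particular if
$dh(x)\ne0$.
\end{lem}

\begin{proof}
We use the microlocal module $\tilde\B_h=\OO_X[\pat_\tau^{\pm1}]\delta$ of
\cite{Sa3}. Its filtration $U$ satisfies
$\pat_\tau U^\gamma=U^{\gamma-1}$, and
$U^\gamma\tilde\B_h\cap\B_h=U^\gamma\B_h$ for $\gamma\le1$. By
\cite[Theorem 0.3]{Sa3}, $\tilde b_h(s)\delta=P\delta$ for an operator $P$
which maps each $U^\gamma$ into $U^{\gamma+1}$. For $\gamma<\alpha$ the
operator $\tilde b_h(s)$ is invertible on $\gr_U^\gamma$. Hence
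$\delta\in U^\alpha$, and then $(s+\alpha)^m\delta\in U^{>\alpha}$. Since
$\pat_\tau^ps=(s-p)\pat_\tau^p$, we get
\[
\pat_\tau^p\delta\in U^\beta\B_h,\qquad
(s+\beta)^m\pat_\tau^p\delta\in U^{>\beta}\B_h .
\]
Now $\ev(\pat_\tau^p\delta)$ is a nonzero constant multiple of $h^{-\alpha}$,
and Theorem \ref{thm:powers} applies.
\end{proof}

\begin{lem}\label{lem:transverse}
Let $h$ be of type $(\alpha,m)$ at $x$. Fix a Whitney stratification of $X$ in
which $h^{-1}(0)$ is a union of strata. If a complex submanifold $X'$ is
transverse at $x$ to the stratum of $x$, then $h|_{X'}$ is of type
$(\alpha,m)$ at $x$.
\end{lem}

\begin{proof}
By induction we may assume that $X'$ is a hypersurface. The characteristic
variety of $\M_h$ lies in the union of the conormal bundles of the strata, so
$X'$ is noncharacteristic near $x$. Apply Theorems \ref{thm:saito}(4) and
\ref{thm:powers}(3).
\end{proof}

In the opposite direction no transversality is needed.

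\begin{pro}\label{pro:lift}
If $h|_H$ is of type $(\alpha,m)$ at $x\in H$, then so is $h$, and
\begin{equation}\label{eq:FV}
F_pV^0\M_h=\OO_X\,h^{-\alpha}\quad\text{near }x.
\end{equation}
Consequently $h$ is of type $(\alpha,m)$ at $x$ as soon as its restriction to
some complex submanifold through $x$ is.
\end{pro}

\begin{proof}
If $A$ is pure of weight $w$, then $A/\sigma A$ is a quotient of
$\psi A/N\psi A$, so its weights are at least $w-1$. By right exactness the
same is true if the weights of $A$ are at least $w$. Take
$A=\M_h/W_{d+m}\M_h$. Then $A/\sigma A$ has weights at least $d+m$, and
$W_{d-1+m}\M_{h|_H}$ maps to zero in it. Therefore $W_{d-1+m}\M_{h|_H}$ lies
in the image of
\[
\psi(W_{d+m}\M_h)\longrightarrow\M_{h|_H}.
\]
By the exactness of $F_p$, the section $(h|_H)^{-\alpha}$ is the restriction
of some $v\in F_pV^0W_{d+m}\M_h$. Theorem \ref{thm:powers}(1) gives
$v=e\,h^{-\alpha}$ with $e$ holomorphic, and $e|_H=1$. So $e$ is a unit and
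$h^{-\alpha}\in F_pV^0W_{d+m}\M_h$. This proves the first assertion and, with
Theorem \ref{thm:powers}(1), also \eqref{eq:FV}. The last assertion follows by
induction on the codimension.
\end{proof}

\section{Nearby cycles, nilpotency and growth along arcs}

In this section we first bound the order of nilpotency of $N$ on one
particular section. Then we translate the bound into an estimate for
integrals.

\subsection{Nilpotency}\

Let $Z$ be a complex manifold of dimension $d$. Let $g(z,\sigma)$ be
holomorphic near $(z_0,0)\in Z\times\CC$, and let $y(\sigma)$ be a nonzero
holomorphic germ with $y(0)=0$. We introduce one more variable $\theta$ and
put
\begin{equation}\label{eq:Phi}
\Phi(z,\theta,\sigma)=g(z,\sigma)+\theta\,y(\sigma).
\end{equation}

\begin{pro}\label{pro:nil}
Suppose that $g_0=g(\cdot,0)$ is of type $(\alpha,m)$ at $z_0$. Then, near
$(z_0,0,0)$, we have $\pat_\theta\Phi^{-\alpha}\in V^0\M_\Phi$ and
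\[
(\sigma\pat_\sigma)^m\,\pat_\theta\Phi^{-\alpha}\in V^{>0}\M_\Phi .
\]
\end{pro}

\begin{proof}
Let $H=\{\sigma=0\}$ and $w=\dim H=d+1$. For small $\sigma\ne0$ we have
$\pat_\theta\Phi\ne0$. Hence $\M_\Phi$ is pure of weight $w+1$ outside $H$,
and the weight filtration of $\Psi=\psi\M_\Phi$ is the monodromy filtration
centered at $w$. We will use two properties of this filtration, which can be
checked on a Jordan block:
\begin{gather}
W_{w+m}\subset\ker N^{m+1}+N\Psi,\label{eq:J1}\\
\ker N^{m+1}\cap W_{w+m-1}=\ker N^m+N(\ker N^{m+2}).\label{eq:J2}
\end{gather}
Let $\Kcal$ be the kernel of $\pi:\Psi\to\M_{\Phi|_H}$. It contains $N\Psi$.

The function $\Phi|_H=g_0$ is of type $(\alpha,m)$ on $H$, by Proposition
\ref{pro:lift} applied to $\theta=0$. So \eqref{eq:FV} holds for $\Phi$. If
$u\in\Psi$ is the class of $\Phi^{-\alpha}$, then $F_p\Psi=\OO_Hu$. As
$\pi(u)=g_0^{-\alpha}$, the map $\pi$ is injective on $F_p\Psi$. That is,
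\begin{equation}\label{eq:FK}
F_p\Kcal=0 .
\end{equation}

The section $g_0^{-\alpha}$ lies in $F_pW_{w+m}$, so it has a preimage in
$F_pW_{w+m}\Psi$. By \eqref{eq:FK} this preimage is $u$. Now \eqref{eq:J1}
gives
\[
u\in F_p(\ker N^{m+1})+F_p(N\Psi),
\]
and the last summand is zero by \eqref{eq:FK}. Since $N$ is $\OO_H$-linear, we
obtain
\begin{equation}\label{eq:Nm1}
N^{m+1}F_p\Psi=0 .
\end{equation}

Next choose a decomposition of pure Hodge modules
\[
\gr^W_{w+m}\Psi=\gr^W_{w+m}\Kcal\oplus\mathcal C .
\]
The first summand has $F_p=0$, so the class of $u$ lies in $\mathcal C$. Then
so does the class of $\pat_\theta u$, because $\mathcal C$ is a
$\DD_H$-submodule. But $\gr^W\pi$ is injective on $\mathcal C$, and
$\pi(\pat_\theta u)=\pat_\theta g_0^{-\alpha}=0$. Hence
$\pat_\theta u\in W_{w+m-1}\Psi$.

We also have $\pat_\theta u\in F_{p+1}\Psi$, and $N^{m+1}\pat_\theta u=0$ by
\eqref{eq:Nm1}. Therefore \eqref{eq:J2} and Theorem \ref{thm:saito}(1),(3)
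give
\[
\pat_\theta u\in F_{p+1}(\ker N^m)+N\bigl(F_p\ker N^{m+2}\bigr).
\]
By \eqref{eq:Nm1}, $N^m$ kills both summands.
\end{proof}

\subsection{Growth along arcs}\

The following notion covers both thimbles and real domains of integration.

\begin{defn}\label{def:adm}
An \emph{admissible family} consists of the following data.
\begin{enumerate}
\item A locally closed complex submanifold $Z$ of dimension $d$ in an affine
space, a holomorphic $d$-form $\omega$ on $Z$, and a compact subanalytic set
$K\subset Z$ with a basis of Stein neighborhoods.
\item A bounded subanalytic set $T\subset\RR^k$ with $0\in\bar T$, and
functions $h_t(z)$, $\varphi_t(z)$ holomorphic near $K\times\bar T$ in
$Z\times\CC^k$.
\item Chains $\Gamma_t=\gamma(t,\cdot)_*\Sigma$ for $t\in T$, where $\Sigma$
is a finite simplicial $d$-chain and $\gamma:T\times|\Sigma|\to K$ is
continuous and subanalytic.
\end{enumerate}
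We require that $h_0-a$ be of type $(\alpha,m)$ at all points of $K$ for every
$a\in\RR$, and that for some $\eta>0$ and all $t\in T$
\[
\Ima h_t\ge0\ \text{ on }\gamma(t,|\Sigma|),\qquad
\Ima h_t\ge\eta\ \text{ on }\gamma(t,|\pat\Sigma|).
\]
\end{defn}

Subanalytic chains satisfy Stokes' theorem (ref.\ \cite{Ha}). In a bounded
subanalytic family their volumes, counted with multiplicity, are uniformly
bounded by the Cauchy--Crofton formula. For $t\in T$, $a\in\RR$ and
$0<y\le1/2$ put
\begin{equation}\label{eq:R}
R(t,a,y)=\int_{\Gamma_t}(h_t-a+iy)^{-\alpha-1}\varphi_t\,\omega ,
\end{equation}
using the principal branch on the upper half plane.

\begin{pro}\label{pro:arc}
Let $(t(\sigma),a(\sigma),y(\sigma))$ be real analytic at $\sigma=0$, with
values in $T\times\RR\times(0,1/2]$ for $\sigma>0$, and with $y(0)=0$. Suppose
that $h_{t(0)}-a(0)$ is of type $(\alpha,m)$ on $K$. Then, along this arc,
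\[
yR=O(|\log\sigma|^{m-1})\qquad(\sigma\to0^+).
\]
\end{pro}

\begin{proof}
Let
\[
\Phi(z,\theta,\sigma)=h_{t(\sigma)}(z)-a(\sigma)+(i+\theta)\,y(\sigma),
\]
which has the form \eqref{eq:Phi}. By a section we mean a section of $\M_\Phi$
near the compact set $K'=K\times\{0\}\times\{0\}$.

We first fix the boundary of the chains. Take a small $\sigma_0>0$, and add to
$\Gamma_{t(\sigma)}$ the chain swept out by $\pat\Gamma_{t(\sigma')}$ for
$\sigma\le\sigma'\le\sigma_0$. The resulting chain $\Gamma'_\sigma$ has
bounded volume, and its boundary is independent of $\sigma$. For
$|\theta|\le1/2$ we have $\Ima\Phi\ge y(\sigma)/2$ on $\Gamma'_\sigma$, and
$\Ima\Phi\ge\eta/2$ on the added part and on the boundary. For a section $v$
and small $\sigma>0$ put
\[
\langle v\rangle(\sigma)=\int_{\Gamma'_\sigma}v(z,0,\sigma)\,\omega .
\]
Nearby chains $\Gamma'_\sigma$ are homologous in $\{\Ima\Phi>0\}$, and
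holomorphic forms of top degree are closed. Hence
$\pat_\sigma\langle v\rangle=\langle\pat_\sigma v\rangle$.

We claim that there is one integer $L\ge0$ such that
\begin{equation}\label{eq:moderate}
\langle v\rangle=O(\sigma^{-L})
\quad\text{for every section $v$ of }V^0\M_\Phi .
\end{equation}
Let $\DD'$ be the ring of differential operators which do not involve
$\pat_\sigma$. By Theorem \ref{thm:saito}(2), the sheaves
$F_kV^0/\sigma F_kV^0$ form a good filtration of $V^0/V^1$. By Nakayama's
lemma there is thus a $k_0$ with
\[
F_{k_0+j}V^0=F_j\DD'\cdot F_{k_0}V^0\quad\text{along }K',
\text{ for all }j\ge0.
\]
By Cartan's theorems A and B, there are finitely many sections $v_j$ such that
every section of $V^0$ is a sum $v=\sum P_jv_j$, where the $P_j$ are composed
of functions, vector fields on $Z$ and $\pat_\theta$. As $y(\sigma)$ is
bounded below by a power of $\sigma$, we can choose $L$ so that
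$v_j=O(\sigma^{-L})$ on $\Gamma'_\sigma$, uniformly for small complex
$\theta$. Integration by parts gives a finite sum
\[
v\,\omega=\sum_{j,l}\pat_\theta^l(v_j\,\omega_{jl})+d_Z\varpi .
\]
Here the $\omega_{jl}$ are holomorphic $d$-forms on $Z$ depending
holomorphically on $(\theta,\sigma)$, and $\varpi$ has coefficients in
$\M_\Phi$. The integral of each term of the sum is $O(\sigma^{-L})$ by the
Cauchy estimates in $\theta$. The integral of $\varpi$ over
$\pat\Gamma'_\sigma$ is bounded, since $|\Phi|\ge\eta/2$ there. This proves
\eqref{eq:moderate}.

Now take
\[
v=\varphi_{t(\sigma)}\,\pat_\theta\Phi^{-\alpha}
=-\alpha\,y\,\varphi_{t(\sigma)}\Phi^{-\alpha-1},
\]
so that $\langle v\rangle=-\alpha\,yR+O(1)$. By Proposition \ref{pro:nil},
$v\in V^0$ and $(\sigma\pat_\sigma)^mv\in V^{>0}$. By Theorem
\ref{thm:saito}(2) and compactness, there are finitely many $a_j>0$ such that
\[
\prod_j(\sigma\pat_\sigma-a_j)\,(\sigma\pat_\sigma)^mv
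\in V^{L+1}=\sigma^{L+1}V^0 .
\]
Thus \eqref{eq:moderate} gives
$\prod_j(\sigma\pat_\sigma-a_j)(\sigma\pat_\sigma)^m\langle v\rangle
=O(\sigma)$. Fix $\varepsilon>0$ smaller than $1$ and than all $a_j$. If a
function $G$ satisfies $(\sigma\pat_\sigma-a_j)G=O(\sigma^\varepsilon)$, then
$G=O(\sigma^\varepsilon)$ by integration. Hence
$(\sigma\pat_\sigma)^m\langle v\rangle=O(\sigma^\varepsilon)$. So
$(\sigma\pat_\sigma)^{m-1}\langle v\rangle$ is bounded, and $m-1$ more
integrations finish the proof.
\end{proof}

\section{Global estimate}

To pass from arcs to the whole parameter space we need some real analytic
geometry. A function on a subanalytic set is \emph{constructible} if it is a
polynomial in subanalytic functions and logarithms of positive subanalytic
functions.

\begin{thm}[\cite{CLR}, \cite{CM}, \cite{DM}]\label{thm:constr}\
\begin{enumerate}
\item If $G(b,x)$ is subanalytic and integrable in $x$ for each $b$, then
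$\int G(b,x)\,dx$ is a constructible function of $b$.
\item Constructible functions are definable in the o-minimal structure
$\RR_{\mathrm{an},\exp}$. In particular, if $G(b,a)$ is constructible and
continuous in $a\in\RR$, then $\RR$ can be divided into intervals on which
$G(b,\cdot)$ is monotone, in number bounded independently of $b$.
\end{enumerate}
\end{thm}

Since $\alpha$ is rational, the real and imaginary parts of the integrand of
\eqref{eq:R}, pulled back to $\Sigma$, are subanalytic. So those of $R$ are
constructible.

\begin{lem}\label{lem:rect}
Let $\Omega$ be a bounded subanalytic set, $G_1,\dots,G_r$ subanalytic
functions on $\Omega$, and $(b_j)$ a sequence in $\Omega$. After passing to a
subsequence, there is a map $\phi$, analytic near the origin of some $\RR^l$,
with the following properties.
\begin{enumerate}
\item $\phi$ maps a cube $Q=(0,\varepsilon)^l$ into $\Omega$, and
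$b_j=\phi(w^{(j)})$ with $w^{(j)}\in Q$ and $w^{(j)}\to0$.
\item On $Q$, each $G_i\circ\phi$ is zero, or is a Laurent monomial times a
function analytic and nonzero at $0$.
\end{enumerate}
\end{lem}

\begin{proof}
Regard the $G_i$ as maps to $\mathbb P^1(\RR)$. Their joint graph $E$ is a
relatively compact subanalytic subset of an analytic manifold. By Hironaka's
rectilinearization theorem \cite[Theorem 0.2]{BM}, $\bar E$ is covered by the
images of compact sets under finitely many analytic maps from Euclidean
spaces, under each of which the preimage of $E$ is a union of quadrants. So a
subsequence of $(b_j)$ lifts to a convergent sequence in one quadrant.

Restrict to the linear span of this quadrant. Near the limit point each $G_i$
is a quotient of analytic functions without common zeros. By local blowings-up
\cite[Theorem 4.4]{BM} we make the coordinates of the quadrant, and those of
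the numerators and denominators which are not identically zero, simultaneously
monomials times units. A further subsequence lifts to a convergent sequence
lying in one quadrant of a chart centered at its limit. Restrict to the span
of that quadrant and change signs of coordinates.
\end{proof}

\begin{pro}\label{pro:global}
For an admissible family there are $\epsilon,C>0$ such that
\[
|y\,R(t,a,y)|\le C\bigl(\log(1/y)\bigr)^{m-1}
\]
for all $t\in T$ with $|t|<\epsilon$, all $a\in\RR$ and $0<y\le1/2$.
\end{pro}

\begin{proof}
Put $\ell=\log(1/y)$. The function $R$ is bounded for large $|a|$, so it is
enough to consider a set $\Omega=T\times[-A,A]\times(0,1/2]$. Suppose that the
proposition fails. Then $|yR|\,\ell^{1-m}\to\infty$ along a sequence
$(t_j,a_j,y_j)\in\Omega$ with $t_j\to0$.

Apply Lemma \ref{lem:rect} to $y$ and to the subanalytic functions occurring
in the real and imaginary parts of $yR$. Write $\phi(w)=(t(w),a(w),y(w))$, so
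that $t(0)=0$. On a small cube $Q$ we obtain
\begin{equation}\label{eq:series}
(yR)\circ\phi=\sum_\nu\sum_\kappa c_{\kappa\nu}\,w^\kappa(\log w)^\nu .
\end{equation}
Here $\nu$ runs over finitely many multi-indices, $\kappa\in\ZZ^l$ is bounded
below, and the series converge absolutely. Such an expression vanishes on a
set of positive measure only if all its coefficients are zero.

We first find enough arcs. For a nonempty $S\subset\{1,\dots,l\}$ write
$w=(w_S,w')$. The holomorphic function
\[
(z,w')\longmapsto h_{t(0,w')}(z)-a(0,w')
\]
restricts to $h_0-a(0)$ at $w'=0$. By Proposition \ref{pro:lift} it is of type
$(\alpha,m)$ near $K\times\{0\}$. Choose a Whitney stratification adapted to
its zero set. The critical values of $w'$ on the strata lie in a countable
union of complex submanifolds of positive codimension, and this union meets
the real subspace in a null set. So, by Lemma \ref{lem:transverse},
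$h_{t(0,w')}-a(0,w')$ is of type $(\alpha,m)$ on $K$ for almost all small real
$w'$.

Fix such a $w'$ with positive entries, and put $w_i=\sigma^{e_i}$ for
$i\in S$, where the $e_i$ are positive integers. If some $w_i$ with $i\in S$
divides $y(w)$, Proposition \ref{pro:arc} shows that \eqref{eq:series} is
$O(|\log\sigma|^{m-1})$ on this arc. Otherwise $y$ is bounded below on the
arc, and \eqref{eq:series} is bounded.

Now let $c_{\kappa\nu}\ne0$. Taking $S=\{i\}$ and looking at the leading term
in $w_i$, we get:
\begin{enumerate}
\item[(i)] $\kappa_i\ge0$ for all $i$;
\item[(ii)] if $\kappa_i=0$ and $\nu_i>0$, then $w_i$ divides $y(w)$.
\end{enumerate}
For general $S$, the terms with $\kappa_S=0$ form a polynomial in
$(\log w_i)_{i\in S}$ whose coefficients are functions of $w'$. By (i), the
sum of the other terms tends to zero on our arcs. Since the $e_i$ are
arbitrary, this polynomial has degree at most $m-1$ for almost all $w'$. Hence
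\begin{enumerate}
\item[(iii)] $\sum_{i:\,\kappa_i=0}\nu_i\le m-1$.
\end{enumerate}

Group the terms of \eqref{eq:series} according to $\nu$ and to
$S=\{i:\kappa_i=0\}$. By (i), each of the finitely many groups is bounded near
$0$ by a constant times
\[
\prod_{i\in S}|\log w_i|^{\nu_i}\prod_{i\notin S}w_i|\log w_i|^{\nu_i}.
\]
The second product is bounded. If $w_i$ divides $y(w)$, then
$|\log w_i|=O(\ell)$. So the first product is $O(\ell^{m-1})$ by (ii) and
(iii). This contradicts the choice of the sequence.
\end{proof}

\begin{thm}\label{thm:general}
For an admissible family there are $\epsilon,C>0$ such that
\[
\Bigl|\int_{\Gamma_t}e^{i\lambda h_t}\varphi_t\,\omega\Bigr|
\le C\lambda^{-\alpha}(\log\lambda)^{m-1}
\]
for all $\lambda\ge2$ and all $t\in T$ with $|t|<\epsilon$.
\end{thm}

\begin{proof}
Denote the integral by $I(\lambda,t)$. For $\Ima\zeta>0$ we have
$\zeta^{-\alpha-1}=c\int_0^\infty e^{i\lambda\zeta}\lambda^\alpha\,d\lambda$
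with a constant $c\ne0$. Hence
\[
R(t,a,y)=c\int_0^\infty e^{-i\lambda a}\,e^{-\lambda y}\lambda^\alpha
I(\lambda,t)\,d\lambda .
\]
The function $R$ is smooth in $a$ and is $O(|a|^{-\alpha-1})$ at infinity.
Fourier inversion and integration by parts give
\[
2\pi|c|\,e^{-\lambda y}\lambda^\alpha|I(\lambda,t)|
=\Bigl|\int_\RR e^{i\lambda a}R\,da\Bigr|
\le\frac1\lambda\int_\RR|\pat_aR|\,da .
\]
By Theorem \ref{thm:constr}(2), applied to the real and imaginary parts of
$R$, the last integral is at most $C'\sup_a|R|$ with $C'$ independent of
$(t,y)$. Take $y=1/\lambda$ and use Proposition \ref{pro:global}.
\end{proof}

\section{Thimbles and real phases}

From now on $(\alpha,m)$ are the invariants of $f$. If $\alpha$ is an integer
we add the square of a new variable $z_0$. By \cite[Theorem 0.8]{Sa3},
\begin{equation}\label{eq:susp}
\tilde b_{f+z_0^2}(s)=\tilde b_f(s+\tfrac12),
\end{equation}
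so the invariants become $(\alpha+\frac12,m)$.

\begin{proof}[Proof of Theorem \ref{thm:complex}]
The Morse pairs with $t$ in a small closed ball form a bounded subanalytic
subset of $\CC^{k+1}=\RR^{2k+2}$, and $u\to0$ as $t\to0$. The pairs of spaces
in \eqref{eq:thimble} form a subanalytic family over this set. By Hardt's
triviality theorem and triangulation (ref.\ \cite[Chapters 8, 9]{Dr}), the set
is a finite union of subanalytic pieces $T$, over each of which the family is
subanalytically homeomorphic to the product of $T$ with a fixed simplicial
pair. Let $\Sigma$ be a relative cycle generating the $n$-th homology of this
pair. Its images represent $\pm\Gamma_{t,u}$. The integral depends only on the
relative class, since holomorphic $n$-forms are closed and vanish on complex
hypersurfaces. Pieces with $0\notin\bar T$ can be discarded.

Suppose $\alpha\notin\ZZ$. Take $K=\bar D$, $\omega=dz_1\wedge\dots\wedge dz_n$
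and the phase $h_{t,u}=i(f_t-u)$. Its imaginary part is nonnegative on the
chain and equals $\eta$ on the boundary. The only critical point of $if$ on
$K$ is $0$, so Lemma \ref{lem:b} shows that the family is admissible. Theorem
\ref{thm:general} gives the estimate.

If $\alpha\in\ZZ$, use instead $K=\bar D\times[-1,1]$, the chains
$\Gamma_{t,u}\times[-1,1]$ and the phase $i(f_t-u+z_0^2)$. By \eqref{eq:susp}
this family is admissible for $(\alpha+\frac12,m)$. The integral is multiplied
by $\int_{-1}^1e^{-\lambda z_0^2}dz_0\ge\lambda^{-1/2}$, and the estimate
follows again.
\end{proof}

A smooth cutoff function is not subanalytic. We get around this by lifting the
real integral to a sphere of large dimension.

\begin{lem}\label{lem:sphere}
Let $f$ be as in Theorem \ref{thm:real}, with $\alpha\notin\ZZ$, and let
$q>2\alpha$ be an integer. Put
\[
Z=\{(x,x')\in\CC^n\times\CC^q:\ x\cdot x+x'\cdot x'=r^2\},\qquad
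K=Z\cap\RR^{n+q}.
\]
If $r>0$ is small, then for every $a\in\RR$ the function $f(x)-a$ on $Z$ is of
type $(\alpha,m)$ at all points of $K$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:b}, $f$ is of type $(\alpha,m)$ on a complex ball around
$0$. Choose a Whitney stratification of the ball adapted to $f^{-1}(0)$. After
shrinking the ball, we may assume that $0$ is the only critical value of $f$,
and that all Euclidean spheres centered at $0$ are transverse to the strata.
Let $r$ be smaller than the radius of the ball. Let $(x,x')\in K$. We may
assume that $f(x)=a$.

Suppose $a=0$, and let $S$ be the stratum of $x$. As a function of $(x,x')$,
$f$ is of type $(\alpha,m)$ by Proposition \ref{pro:lift}. We claim that $Z$
is transverse to $S\times\CC^q$ at our point. This is clear if $x'\ne0$. If
$x'=0$, then $|x|=r$ and the form $\sum\bar x_j\,dx_j$ is nonzero on $T_xS$.
Since $x$ is real, this form is $x\cdot dx$, which proves the claim. Now Lemma
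\ref{lem:transverse} applies.

Suppose $a\ne0$, so that $df(x)\ne0$. If our point is not critical for $f|_Z$,
Lemma \ref{lem:b} applies. Otherwise $df=c\,(x\cdot dx+x'\cdot dx')$ there,
with $c\ne0$, and so $x'=0$. On the submanifold of $Z$ parametrized by
\[
v\longmapsto\bigl((1-v\cdot v/r^2)^{1/2}\,x,\ v\bigr),\qquad v\in\CC^q,
\]
we have $f-a=-\frac c2\,v\cdot v+O(|v|^4)$. The reduced Bernstein--Sato
polynomial of this Morse function is $s+q/2$, and $q/2>\alpha$. Lemma
\ref{lem:b} and Proposition \ref{pro:lift} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:real}]
Suppose first that $\alpha\notin\ZZ$. Take $Z$ and $K$ from Lemma
\ref{lem:sphere}. The set $K$ is polynomially convex, being a compact subset
of $\RR^{n+q}$. Take the sphere $K$ itself as the chain, the Gelfand--Leray
form of $x\cdot x+x'\cdot x'$ as $\omega$, and the phase
$f_t(x)+\xi\cdot x$ with real parameters $(t,\xi)$. This family is admissible.
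The image of $\omega|_K$ in $\RR^n$ is a nonzero multiple of $\mu(x)\,dx$,
where $\mu(x)=(r^2-|x|^2)_+^{q/2-1}$. So Theorem \ref{thm:general} gives
\begin{equation}\label{eq:mu}
\Bigl|\int e^{i\lambda(f_t(x)+\xi\cdot x)}\mu(x)\,dx\Bigr|
\le C\lambda^{-\alpha}(\log\lambda)^{m-1}
\qquad(|t|,|\xi|<\epsilon).
\end{equation}
Let $U=\{|x|<r/2\}$. For $\chi\in C_c^\infty(U)$ write
$\chi/\mu=\int e^{i\xi\cdot x}G(\xi)\,d\xi$. Then
\[
\int e^{i\lambda f_t}\chi\,dx
=\int G(\xi)\int e^{i\lambda(f_t+\lambda^{-1}\xi\cdot x)}\mu\,dx\,d\xi .
\]
For $|\xi|<\epsilon\lambda$ we estimate the inner integral by \eqref{eq:mu}.
For $|\xi|\ge\epsilon\lambda$ it is at most
$\|\mu\|_{L^1}(|\xi|/\epsilon\lambda)^\alpha$. Since $\alpha\le n/2$, the
Cauchy--Schwarz inequality gives
\[
\int(1+|\xi|)^\alpha|G(\xi)|\,d\xi\le C\|\chi\|_{C^{n+1}} .
\]
This proves \eqref{eq:real}, even with the $C^{n+1}$ norm.

If $\alpha\in\ZZ$, apply this in $n+1$ variables to $f_t(x)+x_0^2$ and
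$\chi(x)\chi_0(x_0)$, where $\chi_0$ is a fixed cutoff function with
$\chi_0(0)=1$. By stationary phase,
$|\int e^{i\lambda x_0^2}\chi_0\,dx_0|\ge\lambda^{-1/2}$ for large $\lambda$.
Now \eqref{eq:susp} gives \eqref{eq:real} for large $\lambda$, and for bounded
$\lambda$ it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
Let $e_1,\dots,e_k$ be monomials forming a basis of the Jacobian ring of $f$.
By Mather's versality theorem (ref.\ \cite[Vol.\ I, \S8]{AGV}), every
$C^\infty$ deformation of $f$ is induced near the origin from
$f+\sum t_je_j$, by a smooth map of the parameters and a smooth family of
coordinate changes. Hence Theorem \ref{thm:real} holds for $C^\infty$
deformations of $f$.

Suppose that the corollary fails. Then for each $j$ there are $g_j$ with
$\|g_j\|_{C^j}\le2^{-j^2}$, an amplitude supported in $|x|<1/j$, and a
$\lambda_j\ge2$, which violate the estimate with $C=j$. Let $\chi_1$ be a real
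smooth function supported in $(3/4,5/4)$ with $\chi_1(1)=1$. Then
\[
f_t(x)=f(x)+\sum_j\chi_1(2^jt)\,g_j(x),\qquad t\in\RR,
\]
is a $C^\infty$ deformation of $f$, and $f_{2^{-j}}=f+g_j$. This is a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:newton}]
Since $f$ is nondegenerate over $\CC$, a toric modification resolves it over a
complex neighborhood of $0$. For a component $E$ of the total transform, let
$a_E$ and $k_E$ be the orders of $f$ and of the Jacobian along $E$. By
\cite{Va} we have $(k_E+1)/a_E\ge1/\rho$, and at most $r$ components with
equality pass through any point. By the theorem of Kashiwara and Lichtin
(ref.\ \cite[\S10]{Ko}), $b_f(s)$ divides a finite product
$b(s)b(s+1)\cdots b(s+j)$, where $b$ is the least common multiple of the
polynomials
\[
\prod_{E\ni P}\ \prod_{i=1}^{a_E}(a_Es+k_E+i)
\]
over the points $P$ above $0$. So either $\alpha>1/\rho$, or $\alpha=1/\rho$
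and $m\le r$. In both cases the corollary follows from Theorem
\ref{thm:real}.
\end{proof}

\end{document}
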